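\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\W}{\mathcal W}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nat}{\natural}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Blow-up for the Oldroyd-B model with slip]
{Finite time blow-up of smooth solutions to the incompressible Oldroyd-B model with slip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that smooth solutions of the viscous incompressible Oldroyd-B model with slip (the Johnson--Segalman model) can break down in finite time. The result covers the slip parameters $-1<b<0$ in $\R^3$ and $0<|b|<1$ in $\R^2$, with or without damping. There is no force and no boundary. The fluid starts from rest, the initial stress is a Schwartz function, and the conformation tensor is uniformly positive definite. The singularity is produced by nested thin shear layers, which concentrate the elastic stress into a stable innermost layer. This layer then amplifies the next generation from data that are smaller than every power of their wavelength.
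\end{abstract}

\maketitle

\section{Introduction}

Models of Oldroyd type describe a Newtonian solvent carrying an elastic stress. In dimension $d=2,3$, the incompressible system is
\begin{equation}\label{OB}
\begin{cases}
u_t+u\cdot\nabla u-\mu\Delta u+\nabla p=\mu_1\nabla\cdot\tau,\qquad (t,x)\in\R^+\times\R^d,\\
\tau_t+u\cdot\nabla\tau+a\tau+Q(\tau,\nabla u)=\mu_2D(u),\\
\nabla\cdot u=0.
\end{cases}
\end{equation}
Here $\tau$ is a symmetric matrix, $D(u)$ and $\Omega(u)$ are the symmetric and skew parts of $[\nabla u]_{ij}=\partial_ju_i$, and
\[
Q(\tau,\nabla u)=\tau\Omega(u)-\Omega(u)\tau+b\big(D(u)\tau+\tau D(u)\big).
\]
We take $\mu,\mu_1,\mu_2>0$ and $a\ge0$. The number $b\in[-1,1]$ is the slip parameter, and $|b|<1$ gives the fluids of Johnson and Segalman \cite{JS}. For $b\ne0$ the physical states are those whose conformation tensor
\[
\mathsf C=I-\frac{2b}{\mu_2}\,\tau
\]
is positive definite. The flow preserves this condition.

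Guillop\'e and Saut \cite{GS} obtained local strong solutions, and global ones for small data and small coupling. Chemin and Masmoudi \cite{CM} developed the theory in critical spaces. Zhu \cite{Zhu} showed that damping is not needed: for $a=0$ and $d=3$, the solution is global if $|\nabla|^{-1}(u_0,\tau_0)$ is small in $H^3$. This was extended to critical spaces in \cite{CH,Zhai}.

For large data, global solutions are known for one-dimensional shear flows \cite{GS2}, in the weak sense when $b=0$ \cite{LM}, and in the plane with stress diffusion \cite{CK}. For smooth solutions of \eqref{OB} itself there are continuation criteria \cite{CM,LMZ,Peng}; see also the survey \cite{RT}. We know of no published example of a singularity arising from smooth finite energy data, for any value of $b$.

Our main result gives such examples.

\begin{theorem}\label{thm}
Let $\mu,\mu_1,\mu_2>0$ and $a\ge0$. Suppose that $d=3$ and $-1<b<0$, or that $d=2$ and $0<|b|<1$. For every $\varepsilon>0$ there is a symmetric $\tau_0$ in the Schwartz class $\mathcal S(\R^d)$, with
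\[
\mathsf C_0\ge(1-\varepsilon)I,\qquad \|\tau_0\|_{L^1}+\|\tau_0\|_{L^2}\le\varepsilon,
\]
such that the smooth solution of \eqref{OB} with data $(0,\tau_0)$ has maximal existence time $T^*\le\varepsilon$. Moreover,
\[
\sup_{t<T^*}\|u(t)\|_{L^\infty}\le\varepsilon,\qquad \int_0^{T^*}\|\nabla u(t)\|_{L^\infty}\,dt=\infty .
\]
\end{theorem}

\begin{remark}
In $\R^3$ these data satisfy every hypothesis of \cite{Zhu} except smallness. So, for $-1<b<0$, smallness cannot be removed from that theorem, even if damping is added.
\end{remark}

\begin{remark}
The theorem does not cover the corotational case $b=0$, the cases $b=\pm1$ without slip, or $0<b<1$ in $\R^3$. Our mechanism uses stretching of the stress, which needs $b\neq0$, and the shear banding instability, which needs $|b|<1$.
\end{remark}

The main difficulty is the smoothness of the data. A perturbation of frequency $\lambda$ must start smaller than every power of $\lambda^{-1}$. A stress of size $M$ amplifies it at a rate comparable to $M$, so this stress has to survive much longer than $M^{-1}\log\lambda$, although it is unstable. We therefore keep the large stress in a thin layer which is stable to perturbations with its own normal. Inside it we grow $J$ nested layers, each of which slips once by a finite amount. Together they stretch one more layer, whose stress increases by a factor at least $e^{cJ}$. The next generation runs faster by this factor, and it finishes before the unstable surroundings can react. The layers fill a small fraction of the volume, so they hardly disturb the earlier flow.

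Several ideas come from earlier work. The cascade in which each layer amplifies the next is due to C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}; see also \cite{ABC,Zheng}. From the unforced Euler construction of OpenAI \cite{OE} we take the plan of building exact solutions with summable changes of the data, in Lagrangian variables with an auxiliary angle. The phase plane of a single shear layer goes back to Malkus, Nohel and Plohr \cite{MNP}. Nested laminates are classical in homogenization \cite{Milton}, and we compare the growth of linear and quadratic terms as in Grenier \cite{Grenier}. The new ingredients are the amplifier of Section 2 and the estimates for sparse layers in Section 3.

We now fix the normalization. By scaling, $\mu=\mu_1=1$. In the plane, the substitution $\tau\mapsto\tau-(\tr\tau)I$ changes $b$ to $-b$ and $\mathsf C$ to its adjugate. So we may assume $\alpha:=-b\in(0,1)$. Put
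\[
\alpha_\pm=\frac{1\pm\alpha}2,\quad \kappa=\sqrt{\alpha_-/\alpha_+},\quad w=\sqrt{1-\alpha^2},\quad \beta=\frac{\mu_2}{2\alpha},\quad \sigma=\tau+\beta I,
\]
\[
\B(A,\sigma)=(\alpha_+A-\alpha_-A^\top)\sigma+\sigma(\alpha_+A-\alpha_-A^\top)^\top .
\]
The stress equation becomes $\sigma_t+u\cdot\nabla\sigma=\B(\nabla u,\sigma)-a(\sigma-\beta I)$. Constants $c,C$ depend only on $\alpha,\beta,a$. We use a large integer $J$ and a number $L$ which is large in terms of $J$. The symbols $o(\cdot)$ and $O_J(\cdot)$ refer to $L\to\infty$ with $J$ fixed.

\section{Shear layers}

\subsection{The layer equation}
A \emph{history} is a triple $(A,\sigma,F)$ of matrix functions of time such that
\[
\tr A=0,\qquad \sigma'=\B(A,\sigma)-a(\sigma-\beta I),\qquad F'=AF .
\]
It represents the velocity gradient, stress and deformation of one particle. Fix a unit vector $k$ and put $\tilde k=F^{-\top}k$, $n=\tilde k/|\tilde k|$ and $P_n=I-n\otimes n$. A \emph{layer} with conormal $k$ over this history is a history of the form
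\begin{equation}\label{layer}
\sigma^\nat=\sigma+S,\quad A^\nat=A-s\otimes n,\quad F^\nat=F+h\otimes k,\qquad s=P_nSn,\quad h\cdot n=0 .
\end{equation}
The formula for $s$ expresses continuity of the tangential traction. The two histories have the same $\tilde k$, and
\begin{equation}\label{Seq}
S'=\B(A,S)-\B(s\otimes n,\sigma+S)-aS,\qquad h'=Ah-s/|\tilde k| .
\end{equation}
A dot will always denote a linear variation. The linearized equation is
\[
\dot S'=\B(A^\nat,\dot S)-\B(\dot s\otimes n,\sigma^\nat)-a\dot S,\qquad \dot s=P_n\dot Sn .
\]
We call its solution operator $\Phi(t,t')$ the \emph{propagator} of the layer. Since $|n'|\le C|A^\nat|$, we have
\[
\dot s'=(\alpha_-P_n\sigma^\nat P_n-\alpha_+\sigma^\nat_{nn})\dot s+O\big((|A^\nat|+a)|\dot S|\big).
\]
Let $r$ be the largest eigenvalue on $n^\perp$ of the matrix in the first term. Gr\"onwall's inequality for $|\dot s|+\vartheta|\dot S|$ gives, for $0<\vartheta\le1$ and $t'\le t$,
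\begin{equation}\label{Phi}
|\Phi(t,t')|\le\frac C\vartheta\exp\int_{t'}^t\Big[(r+C\vartheta|\sigma^\nat|)^++\frac C\vartheta(|A^\nat|+a)\Big].
\end{equation}

For the rest of this section all histories are \emph{planar}. If $d=3$, this means that $k_3=0$, that the matrices are block diagonal with blocks of sizes $2$ and $1$, and that $S_{33}=0$. We work with the $2\times2$ block. In the positively oriented frame $(l,n)$ put
\[
E=\alpha(A_{nn}-A_{ll}),\quad \gamma=A_{ln}+A_{nl},\quad m=\alpha_-\sigma_{ll}+\alpha_+\sigma_{nn},\quad N=\alpha_-\sigma_{ll}-\alpha_+\sigma_{nn},
\]
and write $N+iw\sigma_{ln}=qe^{i\varphi}$. Then $q^2=m^2-w^2\det\sigma$. Up to terms of size $O((a+|A_{33}|)|\sigma|+a\beta)$,
\begin{equation}\label{mNS}
m'=-EN,\qquad N'=-Em+w^2\gamma\sigma_{ln},\qquad \sigma_{ln}'=-\gamma N .
\end{equation}
This system conserves $\det\sigma$. When $\sigma$ has rank one, it reads
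\begin{equation}\label{polar}
\varphi'=-w\gamma+E\sin\varphi,\qquad q'=-Eq\cos\varphi,\qquad w\gamma=\Sigma-q\sin\varphi .
\end{equation}
The last identity defines $\Sigma$. By \eqref{layer}, a history and its layers share the functions $E$ and $\Sigma$.

\subsection{A chain of flips}
In this subsection $a=0$ and $\sigma=|\sigma|\,e\otimes e$. The \emph{slope} of a conormal is $x=(n\cdot e)/(n\cdot e^\perp)$. It satisfies $\tan(\varphi/2)=x/\kappa$, and
\[
r=|\sigma|\,r(x),\qquad r(x)=\alpha_-\frac{1-x^2/\kappa^2}{1+x^2}.
\]
Fix $\varepsilon_0>0$ small in terms of $\alpha$, and put $\varphi_0=\pi/2-\varepsilon_0$ and $x_1=\kappa\tan(\varphi_0/2)$. Over a state of rest ($A=0$), a layer of slope $x_1$ with the same $q$ solves
\[
\varphi'=q(\sin\varphi-\sin\varphi_0).
\]
We call the orbit from $\varphi_0$ to $\pi-\varphi_0$ a \emph{flip}. Its velocity gradient is $\gamma\,l\otimes n$, where $\gamma<0$ decays exponentially at both ends, $|\gamma|\le C\varepsilon_0^2|\sigma|$, and $\int\gamma\,dt=-2\varepsilon_0/w$. A flip decreases $\tr\sigma$, reverses the sign of $N$, and ends in another rank one state of rest.

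Let us follow a second conormal through a flip. In the frame $(e,e^\perp)$, the velocity gradient is $|\gamma|/(1+\kappa^2)$ times $-(1,-\kappa)\otimes(\kappa,1)+O(\varepsilon_0)$. Under the leading matrix, the motion of the conormal contributes $-(x-\kappa)^2$ to $x'$, and the rotation of $e$ contributes $2\alpha_-(1+x^2)$. Hence
\[
x'=\frac{|\gamma|}{1+\kappa^2}\big(\alpha\kappa^2+2\kappa x-\alpha x^2+O(\varepsilon_0)\big)\qquad(|x|\le2).
\]
The polynomial is positive on $[0,\kappa]$ and negative at $-\kappa/2$. Let $\Psi$ be the increasing map which takes the slope before the flip to the slope after it. Then the numbers
\[
x_j=\Psi^{1-j}(x_1)
\]
decrease to a fixed point $x_\infty\in(-\kappa/2,0)$, which is within $O(\varepsilon_0)$ of the negative root of the polynomial. Put $r_j=r(x_j)$. Since $r$ decreases on $[0,\kappa]$ and $r\ge\frac35\alpha_-$ on $[-\kappa/2,0]$,
\begin{equation}\label{rates}
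0<r_1\le r_j,\qquad r_i\le2r_j\qquad(1\le i<j\le\infty).
\end{equation}

Suppose the second conormal enters the flip with slope $x_j$, $2\le j\le\infty$, and let $\tilde l$ be its tangent. It stays on one side of $n$, at an acute angle. Therefore its function $E=-2\alpha\gamma(\tilde l\cdot l)(\tilde l\cdot n)$ is positive, and $\int E\,dt=O(\varepsilon_0)$. For $j=\infty$ we also have, throughout the flip,
\begin{equation}\label{inf}
-\tfrac45\le\sin\varphi\le-c,\qquad \cos\varphi\ge\tfrac35,\qquad |\Sigma|\le0.85\,q .
\end{equation}

After one flip, the conormal of initial slope $x_2$ has slope $x_1$. A second flip can then take place in a layer with this conormal, over the first layer, and so on. We call this sequence the \emph{chain}. Its flips are rotated and rescaled copies of the first one. From now on $\varepsilon_0$ is fixed.

\subsection{Amplification of the stress}
We need a version of the chain that tolerates errors. Let $c_0>0$ be a small constant, to be fixed in Lemma \ref{latch}. We work on the interval
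\[
t_-:=-J^3L\le t\le t_+:=e^{-3c_0J}L,
\]
and in this subsection we assume $a,\beta\le CL^{-2}$. Let $H_0$ be a planar history such that, for a unit vector $e$ in the plane,
\begin{equation}\label{rest}
|\sigma(t_-)-e\otimes e|\le L^{-1},\qquad \|A\|_{L^2(t_-,t_+)}\le L^{-1}.
\end{equation}
Let $k_j$ be the conormal whose slope relative to $e$ at time $t_-$ is $x_j$.

For $j=1,\dots,J$ we shall choose a unit matrix $S_j$ and a number $\zeta_j>0$. The \emph{$j$th family} consists of the layers over $H_{j-1}$ with conormal $k_j$ and
\[
S(t_-)=\zeta S_j,\qquad h(t_-)=0,\qquad 0\le\zeta\le\zeta_j .
\]
Then $H_j$ may be any planar history within $L^{-2}$ of the member $\zeta=\zeta_j$. Here $A-A^\nat$ is measured in $L^2$, while $\sigma-\sigma^\nat$ and $F(F^\nat)^{-1}-I$ are measured uniformly. The \emph{last family}, indexed by $j=\infty$, is defined in the same way over $H_J$.

\begin{lemma}\label{flips}
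One can choose $S_j$ and $\zeta_j$ so that every family satisfies
\begin{equation}\label{seed}
\zeta_j\le e^{-r_jJ^3L+o(L)},\qquad \sup_{t\le0}|S|+\int_{t_-}^0|S|\,dt=o(1).
\end{equation}
For $j\le J$, moreover, $|\sigma^\nat|\le C$ in the whole family. The velocity gradient of $H_j$ differs by $o(1)$ in $L^1$ from the sum of those of the first $j$ flips of the chain, the $i$th flip being centered at a time $(i+1)\sqrt L+O_J(1)$.
\end{lemma}

\begin{proof}
The last assertion holds for $H_0$ by \eqref{rest}. Suppose it holds for the history under the $j$th family. The stress and the conormals of that history solve linear equations, so they follow the chain with uniform error $o(1)$.

\step{First Step.} We show that a small layer keeps growing through the earlier flips. Linearize \eqref{polar} about a flip, for a conormal entering with slope $x_i$, $2\le i\le\infty$, keeping $E$ and $\Sigma$ fixed. With $z=\dot q/(q\dot\varphi)$ we get
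\[
\dot\varphi'=g\dot\varphi,\qquad z'=E\sin\varphi-gz,\qquad g=(q+E)\cos\varphi+qz\sin\varphi .
\]
Take the solution with $z(-\infty)=0$. If $x_i\ge0$, then $0\le\varphi\le\varphi_0$ and $z\ge0$. If $x_i<0$, then $\cos\varphi\ge\frac12$, and $|z|\le\int E=O(\varepsilon_0)$ as long as $g>0$. In both cases $g$ has a positive lower bound and $z(+\infty)=0$. For $i=\infty$, \eqref{inf} gives $z\le0$.

Between flips, the linearized equation for planar $S$ has one simple positive eigenvalue, with direction $z=0$, and its other eigenvalues vanish. The two unit eigenvectors are therefore sinks of the induced flow on the unit sphere. We have just shown that a flip carries each sink to the next sink with the same sign of $\dot\varphi$.

Let $S_j$ be the initial sink, with $\dot\varphi>0$ if $j\le J$ and $\dot\varphi<0$ if $j=\infty$. Fix $\epsilon>0$ small in terms of $J$. We use attraction to the sinks between the flips, and continuous dependence across the finitely many flips. As long as $|S|\le\epsilon$, the direction $S/|S|$ then follows the model direction, with an error that tends to zero with $\epsilon$ and $L^{-1}$. In particular,
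\begin{equation}\label{grow}
|S(t')|\le C_Je^{-c_J(t-t')}|S(t)|\qquad(t'\le t).
\end{equation}

Let $\zeta_j$ be the least $\zeta$ for which $|S|$ reaches $\epsilon$ by the time $(j+1)\sqrt L$. For $j=\infty$ use the time $\sqrt L$ instead. Then \eqref{grow} gives the second part of \eqref{seed}. On $[t_-,0]$ the direction of $S$ is thus $S_j+o(1)$, and its mean growth rate is $r_j+o(1)$. This gives the first part.

\step{Second Step.} Let $j\le J$. After the time $(j+\frac12)\sqrt L$ the underlying history has $\int|A|=o(1)$, so $m^\nat$ changes by $o(1)$. Since $\det\sigma^\nat=o(1)$, we get $|\sigma^\nat|\le C$ for all $\zeta\le\zeta_j$.

Take $\zeta=\zeta_j$ and center time at $(j+1)\sqrt L$. By minimality and \eqref{grow}, which also holds for a slightly larger threshold, $|S|$ reaches $\epsilon$ at a bounded time. Every limit as $L\to\infty$ is a nonconstant layer over a state of rest, and it leaves that state with $\varphi$ increasing. Hence it is a translate of the $j$th flip. To control the tail, subtract the last equations in \eqref{mNS}. Regarding $s$ as a scalar, we find
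\begin{equation}\label{seq}
s'=\big(N^\nat+O(a+|A_{33}|)\big)s+(N-N^\nat)\gamma,\qquad \gamma^\nat=\gamma-s .
\end{equation}
Near the end of the flip, $N^\nat\le-c_J$. While this holds, $\int_{t'}|s|\le C_J(|s(t')|+\int_{t'}|\gamma|)$. The variation of $\sigma^\nat$ is controlled by $\int_{t'}(|s|+|A|+a)$, so the bound on $N^\nat$ persists. This proves the convergence in $L^1$.
\end{proof}

The last family is the amplifier. Put $t_1=(2J+3)\sqrt L$. Let $K$ be the maximum over this family of the largest eigenvalue of $\sigma^\nat(t_1)$. Suppose it is attained at $\zeta=\zeta_*$, with unit eigenvector $e'$ and deformation $F_*=F^\nat(t_1)$.

\begin{lemma}\label{latch}
If $c_0$ is small and $J$ is large, then $e^{4c_0J}\le K\le e^{CJ}$, and the last family has the following properties.
\begin{enumerate}
\item[(i)] $|\sigma^\nat|\le CK$, $\int|s|\,dt=O_J(1)$, and $|\Phi(t,t')|\le e^{Ct_+}$ for $0\le t'\le t$.
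\item[(ii)] For $t\ge t_1$, either $|\sigma^\nat|\le e^{-3c_0J}K$, or there is $c'\in[0,1]$ such that
\[
|\sigma^\nat-c'Ke'\otimes e'|\le e^{-3c_0J}K,\qquad |F^\nat F_*^{-1}-I|\le e^{-3c_0J}.
\]
\item[(iii)] For $\zeta=\zeta_*$, $\ |\sigma^\nat(t_1)-Ke'\otimes e'|\le C/L$ and $\|A^\nat\|_{L^2(t_1,t_+)}\le CJ/L$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{mNS}, $e^{-CJ}\le m^\nat\le e^{CJ}$. Also $|\det\sigma^\nat|+|\sigma^\nat_{33}|\le C/L$ at all times. Hence \eqref{polar} holds up to errors that are $o(1)$ in $L^1$. The function $E$ differs from that of the chain by $o(1)$ in $L^1$, and $\Sigma$ differs by $o(1)$ in $L^1+L^\infty$. The barriers below are strict, so these errors move them only by $o(1)$.

\step{First Step.} Consider a member for which $|S|$ reaches $\epsilon$. Because $\dot\varphi<0$ and $z\le0$, at that moment
\[
\varphi-\varphi^\nat\ge c_J\epsilon,\qquad \log(q^\nat/q)\ge-\epsilon'\epsilon,
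\]
where $\epsilon'\to0$ with $\epsilon$ and $L^{-1}$. Call the layer \emph{locked} if $|\varphi^\nat+\pi|\le\arcsin0.9$. We have
\[
\big(\log(q^\nat/q)\big)'=E(\cos\varphi-\cos\varphi^\nat),\qquad
(\varphi^\nat-\varphi)'=(q^\nat+E)\sin\varphi^\nat-(q+E)\sin\varphi .
\]
Until the layer locks, \eqref{inf} shows that the first expression is nonnegative and the second is at most $-c_J\epsilon$. So it locks within a time $O_J(1)$. The ratio $q^\nat/q$ remains nondecreasing afterwards. Since $0.9\,q^\nat>|\Sigma|$, the layer stays locked.

In the locked state $(\log q^\nat)'\ge0.4E$. The member $\zeta=\zeta_\infty$ locks before the first flip, and all flips have the same $\int E>0$. Therefore $K\ge e^{cJ}$. Before locking $q^\nat\le C$, and afterwards $q^\nat$ is nondecreasing up to $o(1)$, so $|\sigma^\nat|\le CK$.

In the locked state we also have $N^\nat\le r\le-c|\sigma^\nat|$. Now \eqref{grow} and \eqref{seq} give $\int|s|=O_J(1)$. The bound for $\Phi$ follows from \eqref{Phi} with a small constant $\vartheta$. This proves (i).

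\step{Second Step.} After $t_1$ the value of $q^\nat$ changes by $o(1)$. If $q^\nat(t_1)\le K^{1/2}$, the first alternative in (ii) holds.

Otherwise $q^\nat\ge K^{1/4}$ during the last $cJ$ flips and the pause before them, because one flip multiplies $q^\nat$ by at most $C$. The layer is then locked. Since $|\Sigma|\le C$, equation \eqref{polar} gives $|\varphi^\nat+\pi|\le CK^{-1/4}$ during these flips and afterwards. Thus
\[
\sigma^\nat=\alpha_+^{-1}q^\nat\big(n\otimes n+O(K^{-1/4})\big).
\]
This also holds for $\zeta_*$, and it gives the assertion about the stress.

Write $F^\nat=(I+\Gamma\,l\otimes n)F$, so that $\Gamma'=-\alpha^{-1}E\Gamma+\gamma^\nat-\gamma$. Let $[\,\cdot\,]$ denote the difference between our member and the member $\zeta_*$. By \eqref{polar},
\[
[w\Gamma+\varphi^\nat]'=-\alpha^{-1}E\,[w\Gamma+\varphi^\nat]+O\big(|E|\,|[\varphi^\nat]|\big),
\]
up to $o(1)$ in $L^1$. We have $|[\varphi^\nat]|\le C$ always, and $|[\varphi^\nat]|\le CK^{-1/4}$ from the last $cJ$ flips on. Hence $|[\Gamma]|\le Ce^{-cJ}$ for $t\ge t_1$. Together with (iii), this proves (ii) if $c_0$ is small.

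\step{Third Step.} The first bound in (iii) follows from the bounds for $\det\sigma^\nat$ and $\sigma^\nat_{33}$. For the second, we must show that the nested layers do not amplify the residual strain.

After the time $(J+2)\sqrt L$, consider \eqref{seq} for any of the $J+1$ selected layers. Its coefficients $N,N^\nat$ are within $o(1)$ of constants with $|N|\le-N^\nat$ and $N^\nat<0$. For constant coefficients and zero initial value, the map $\gamma\mapsto\gamma^\nat$ is the Fourier multiplier
\[
\frac{i\varpi-N}{i\varpi-N^\nat},\qquad\varpi\in\R,
\]
whose modulus is at most $1$. The actual map therefore has norm at most $1+o(1)$ on $L^2$. The contribution of the initial value is $O_J(e^{-c_J\sqrt L})$ after a further time $\sqrt L$.

The other components of $A+A^\top$ are unchanged in a layer. Passing through the $J+1$ layers in turn, we find $\|A+A^\top\|_{L^2(t_1,t_+)}\le C/L$ for each of them. Finally, $|A^\nat-A|\le|\gamma|+|\gamma^\nat|$, and summation gives (iii).
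\end{proof}

\section{Energy estimate}

\subsection{Preliminary}
We use Lagrangian labels $\xi$, and write $G=F^{-1}$ and $P=\nabla u$. It is convenient to determine the pressure by an auxiliary Stokes problem, whose velocity gradient is a curl free matrix $Z$. Put
\[
A=PG,\quad \bar A=ZG,\quad \mathsf T=A+\sigma-pI,\quad \bar{\mathsf T}=\bar A+\sigma-u\otimes u-pI .
\]
We study the polynomial system
\begin{equation}\label{Lag}
\begin{cases}
u_t=\nabla\cdot(\mathsf TG^\top),\qquad \nabla\cdot(\bar{\mathsf T}G^\top)=0,\qquad \tr\bar A=0,\\
\sigma_t=\B(A,\sigma)-a(\sigma-\beta I),\qquad G_t=-GA,\\
u(0)=0,\qquad G(0)=I,
\end{cases}
\end{equation}
for $U=(u,\sigma,G;P,Z,p)$ on $[0,T]$, with $T\le1$. The \emph{slow} variables $u,\sigma,G$ are always measured in $L^\infty_t$, and the \emph{fast} variables $P,Z,p$ in $L^2_t$. Each monomial in \eqref{Lag} contains at most one fast variable.

\begin{proposition}\label{equiv}
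Suppose a solution of \eqref{Lag} on $\R^d$ differs from the equilibrium $(0,\beta I,I;0,0,0)$ by functions with values in every $H^k$. Then it is the Lagrangian form of a smooth solution of \eqref{OB}.
\end{proposition}

\begin{proof}
Let $X=\xi+\int_0^tu$. Then $\nabla X\,G=I$, so $X$ is a diffeomorphism. Put $\chi=\det G-1$. Subtract the first two equations and use Piola's identity. In Eulerian variables $\bar A$ is a trace free gradient, and
\[
u_t-\Delta u+\nabla\cdot\bar A=u\,\nabla\cdot u+\nabla\cdot\big(\chi(\nabla u-\bar A+u\otimes u)\big)-\chi D_tu,\qquad D_t\chi=-(1+\chi)\nabla\cdot u,
\]
where $D_t=\partial_t+u\cdot\nabla$. Test these equations with the gradient part $v$ of $u$ and with $\chi$. The dissipation $\|\nabla\cdot u\|_2^2$ absorbs the terms containing $\nabla\cdot u$. Gr\"onwall's inequality for $\|v\|_2^2+\|\chi\|_2^2$ gives $v=0$ and $\chi=0$. The first and fourth equations of \eqref{Lag} are now those of \eqref{OB}.
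\end{proof}

Next, we introduce angles. Let
\[
y=(y_0,\theta_1,\theta_2,\dots)\in Y=\R^d\times\prod_i\R/(2\pi\delta_i^{-1}\mathbb Z),\qquad
\nabla=\omega_0\nabla_{y_0}+\sum_i\omega_ik_i\partial_{\theta_i},
\]
and let $\Lambda=\omega_0+\sum_i\omega_i\ge1$. The space $Y$ carries Lebesgue measure, without normalization. On each \emph{leaf} $\xi\mapsto(\omega_0\xi,\ \omega_ik_i\cdot\xi+\mathrm{const})$, the operator $\nabla$ is the usual gradient. A solution on $Y$ means a function which is a solution as in Proposition \ref{equiv} on every leaf. It has a history at each point of $Y$.

Let $|U|_\rho$ be the supremum norm of the holomorphic extension to the strip $\max|\mathrm{Im}\,y|<\rho$, followed by the appropriate norm in time. Throughout this section we assume
\begin{equation}\label{standing}
\dim Y<3J,\quad R\ge e^{J^2},\quad |U|_\rho\le R,\quad \sup|u|\le1,\quad \int_0^T\sup_Y|A-\bar A|\,dt\le1 .
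\end{equation}
All radii that occur are assumed to lie in $[R^{-J^2},1]$.

We shall add one more angle $\theta$, with parameters
\[
\delta\le R^{-J^4},\qquad \omega=\delta^{-2}\Lambda,\qquad |k|=1 .
\]
The new gradient is $\nabla=\nabla'+\omega k\partial_\theta$, where $\nabla'$ is the old one. We write $\av v$ for the mean in $\theta$, and put
\[
v^\circ=v-\av v,\qquad \mathcal Iv=\omega^{-1}\partial_\theta^{-1}v^\circ .
\]
The operator $\mathcal I$ has norm at most $C\delta/\Lambda$ on $L^2$ and on $L^\infty$. \emph{In this section $X\lesssim X'$ means $X\le\delta^{-C/J}X'$.} This notation absorbs the factors $R^{J^2}$ and $\rho^{-3J}$.

A \emph{weight} is a positive nondecreasing function $W(t)$. We write $W\succeq W_0$ if $W/W_0$ is nondecreasing. Let $\|v\|_W$ be the norm of $v/W$ in $L^\infty_tL^2$ or $L^2_tL^2$, according to the type of $v$. Our time-weighted energies are
\[
\|v\|_{\rho,W}=\sum_\nu\frac{\rho^{|\nu|}(1+|\nu|)^{3J}}{\nu!}\,\|\partial^\nu v\|_{We^{|\nu|t}},
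\]
where $\partial^\nu$ runs over the coordinate derivatives.

If $\rho'\le\rho/R$, Cauchy's estimates show that multiplication by $g$ has norm at most $2|g|_\rho$ for $\|\cdot\|_{\rho',W}$. The terms in which $g$ is differentiated contribute at most
\begin{equation}\label{comm}
R\,(\rho'/\rho)\,|g|_\rho\,\|v\|_{\rho',W}.
\end{equation}
If at most one factor is fast, we also have
\begin{equation}\label{prod}
\begin{gathered}
|v/W|_{\rho/3}\lesssim\|v\|_{\rho,W},\\
\|v_1v_2\|_{\rho,W_1W_2}+\delta^{-1/2}\|\av{v_1v_2}\|_{\rho,W_1W_2}\lesssim\|v_1\|_{\rho,W_1}\|v_2\|_{\rho,W_2}.
\end{gathered}
\end{equation}
To see this, use $\|v\|_\infty\le C^J\sum_{\nu_i\in\{0,1\}}\|\partial^\nu v\|_2$. In Leibniz's formula, apply it to the factor with fewer derivatives. For the mean, use in addition
\[
\|\av{v_1v_2}\|_2\le\delta^{1/2}\|v_1\|_{L^\infty_yL^2_\theta}\|v_2\|_2 .
\]
The gain $\delta^{1/2}$ expresses the sparseness of the layers.

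Let $\LL_U$ be the linearization of \eqref{Lag}. It acts on $\dot U$ with $\dot P=\nabla\dot u$, $\dot Z$ curl free, and $\dot\sigma(0)=\dot G(0)=0$. Its coefficients are polynomials in $U$, so it is defined for any tuple $U$. In the equation $\LL_U\dot U=f$, the datum $f$ consists of terms added to the two fluxes, terms added to the first, third, fourth and fifth equations, and the value $\dot u(0)$. The added terms are measured in $L^2_t$, and the initial value by $\|\dot u(0)\|_2/W(0)$.

We say that $U$ is \emph{$(W_0,B)$-stable at radius $\rho$} if
\[
\|\dot U\|_{\rho',W}\le B\|f\|_{\rho',W}\qquad\text{for all } W\succeq W_0 \text{ and } R^{-J^2}\le\rho'\le\rho .
\]

\subsection{\textit{A priori} estimate}
The first estimate uses only the size of the stress.

\begin{lemma}\label{base}
Let $U$ be a solution such that $|\sigma|\le\mm(t)$ and $|A|+|\bar A|+|p|\le3\mm(t)+g(t)$. Suppose that $\mm$ is nondecreasing, $1\le\mm\le R$, and $\|g\|_{L^2}\le1$. Then $U$ is $(\exp(C_1\int_0^t\mm),R^C)$-stable at radius $\rho R^{-C}$, for a constant $C_1$.
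\end{lemma}

\begin{proof}
Put $H=-F\dot G$. Up to terms from $f$,
\begin{equation}\label{var}
\dot A=\dot PG-AH,\qquad H_t=\dot A+AH-HA,\qquad (\mathsf TG^\top)^{\displaystyle\cdot}=(\dot{\mathsf T}-\mathsf TH^\top)G^\top,
\end{equation}
and the same formulas hold for $\bar A$ and $\bar{\mathsf T}$. On each leaf, pass to Eulerian variables. Apply the $L^2$ estimate for the Stokes problem and then the energy estimate for $\dot u$. Integrating over the leaves, we get
\begin{equation}\label{fast}
\frac d{dt}\|\dot u\|_2^2+\|(\dot PG,\dot ZG,\dot p)\|_2^2\le C\big(\|\dot u\|_2^2+\|\dot\sigma\|_2^2+\mathfrak a^2\|H\|_2^2\big)+R^C\|f\|_2^2,
\end{equation}
where $\mathfrak a(t)=1+\sup(|\sigma|+|A|+|\bar A|+|p|)$.

Let $\EE=\|\dot u\|_2^2+\mm\|H\|_2^2+\mm^{-1}\|\dot\sigma\|_2^2$. The equations for $H$ and $\dot\sigma$, together with Young's inequality, give
\[
\EE'\le\big(C\mm+Cg^2+\mm'/\mm\big)\EE+R^C\|f\|_2^2,
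\]
where $\mm'$ may be a measure. Hence $\|\dot U\|_W\le R^C\|f\|_W$ for the stated weights. Apply this to each $\partial^\nu\dot U$ and sum. The commutators are absorbed by \eqref{comm}.
\end{proof}

A \emph{thin layer} over a solution $U$ is a family of layers \eqref{layer}, one for each $(y,\theta)$, over the history of $U$ at $y$. We require that $h(0)=0$, that $S$ and $|\tilde k|$ be holomorphic on the strip of radius $\rho$, that $|\tilde k|$ have modulus at least $R^{-3}$ there, and that
\[
|S|\le R^3e^{-\dist(\mathrm{Re}\,\theta,\bar\theta)^2}
\]
for some $\bar\theta$. We complete it to a tuple $U^\nat$ by
\[
u^\nat=u,\quad \bar A^\nat=\bar A-s\otimes n,\quad p^\nat=p+n\cdot Sn,\quad P^\nat=A^\nat F^\nat,\quad Z^\nat=\bar A^\nat F^\nat .
\]
Then $|U^\nat|_\rho\le R^C$, and $U^\nat$ satisfies the third, fourth and fifth equations of \eqref{Lag}. Both fluxes, applied to $k$, are the same for $U^\nat$ as for $U$. Finally,
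\begin{equation}\label{rankone}
P^\nat-P=h_t\otimes k,\qquad Z^\nat-Z=\bar h\otimes k,\qquad \bar h=\bar Ah-s/|\tilde k| .
\end{equation}

The next lemma says that a thin layer causes no growth beyond that of its own propagator.

\begin{lemma}\label{lin}
Let $U$ be $(W_0,B)$-stable at radius $\rho$, with $1\le B\le R^{J^2}$. Let $U^\nat$ be a thin layer such that, at all real points,
\begin{equation}\label{hypPhi}
|\Phi(t,t')|\le R\,W_1(t)/W_1(t')\qquad(t'\le t).
\end{equation}
Suppose $|U'-U^\nat|_\rho\le\delta^{1/4}$. Then, at radii $\rho'\le\rho R^{-C}$, the problem $\LL_{U'}\dot U=f$ is uniquely solvable, and
\begin{equation}\label{osc}
\|\dot U\|_{\rho',W}\le R^C\big(\|f\|_{\rho',W}+\|\av{\dot U}\|_{\rho',W}\big)\qquad(W\succeq W_1).
\end{equation}
If $W_2\succeq W_0$ and $W_2\succeq W_1$, then $U'$ is $(W_2,BR^C)$-stable at radius $\rho R^{-C}$.
\end{lemma}

\begin{proof}
By a Neumann series, it suffices to prove solvability and \eqref{osc} for $U'=U^\nat$. We drop the sign $\nat$ from the coefficients.

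\step{First Step.} Let $X$ be the flow map of $U$ on a leaf. The gradient of $X+\mathcal Ih$ is $F^\nat+O(\delta^{1/2})$. So this map is a diffeomorphism, and \eqref{fast} holds for $U^\nat$ by perturbation. For every weight, therefore,
\begin{equation}\label{fast2}
\|\dot U\|_W\le R^C\big(\|(\dot\sigma,H)\|_W+\|f\|_W\big).
\end{equation}
With the weight $We^{jt}$, integration in time maps $L^2_t$ to $L^\infty_t$ with norm at most $j^{-1/2}$. Apply this to the equations for $\dot\sigma$ and $H$. We obtain solvability by contraction, and
\begin{equation}\label{crude}
\|\dot U\|_{We^{jt}}\le R^C\|f\|_{We^{jt}}\qquad\text{for } j\ge j_0:=R^C .
\end{equation}

\step{Second Step.} Let $W\succeq W_1$, and put
\[
\EE=\|f\|_W+\|\av{\dot U}\|_W+\delta^{1/3}\|\dot U\|_W+\delta\sum_{|\nu|=1}\big(\|\partial^\nu\dot U\|_W+\|\partial^\nu f\|_W\big).
\]
We claim that $\|\dot U\|_W\le R^C\EE$. Write $\equiv$ for equality up to terms of weighted norm at most $R^C\EE$.

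If $v\perp k$, the curl free condition gives
\[
\omega\partial_\theta(\dot Pv)=(v\cdot\nabla')(\dot Pk)-(k\cdot\nabla')(\dot Pv).
\]
Thus $\dot Pv\equiv0$, and likewise $\dot Zv\equiv0$. Since $(HF)_t\equiv\dot P$, we also have $HFv\equiv0$. Consequently
\[
H\equiv Hn\otimes n,\qquad \dot A\equiv\dot An\otimes n,\qquad H^\top n\equiv(\tr H)n,\qquad n\cdot\dot{\bar A}n\equiv0 .
\]
Moreover $\dot u^\circ=\mathcal I(\dot Pk-k\cdot\nabla'\dot u)$, so $\dot u\equiv0$ in $L^2_t$.

The means of the linearized fluxes are $\equiv0$, because the coefficients differ from those of $U$ by functions with Gaussian decay in $\theta$. Apply $\mathcal I$ to the first two linearized equations. By \eqref{var},
\[
(\dot A+\dot\sigma-\dot pI)n-(\tr H)\mathsf Tn\equiv|\tilde k|^{-1}(\mathcal I\dot u)_t,\qquad
(\dot{\bar A}+\dot\sigma-\dot pI)n-(\tr H)\bar{\mathsf T}n\equiv0 .
\]
Eliminating $\dot p$ and $\dot{\bar A}$, we find
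\begin{equation}\label{Adot}
\dot A\equiv\Big(-P_n\dot\sigma n+(\tr H)\big(P_n\bar{\mathsf T}+\mathsf T-\bar{\mathsf T}\big)n+|\tilde k|^{-1}(\mathcal I\dot u)_t\Big)\otimes n .
\end{equation}
We insert \eqref{Adot} successively into
\[
(\tr H)_t\equiv\tr\dot A,\qquad \dot\sigma_t\equiv\B(A,\dot\sigma)+\B(\dot A,\sigma)-a\dot\sigma,\qquad (GHF)_t\equiv G\dot AF .
\]
In each equation, the coefficient of $(\mathcal I\dot u)_t$ depends only on $\sigma$ and $G$. Its time derivative is thus bounded by $R^C$ in $L^2_tL^\infty$. Since $\mathcal I\dot u\equiv0$ in $L^\infty_t$, an integration by parts in time removes this term.

The first equation then has the coefficient $n\cdot(A-\bar A+u\otimes u)n$, whose time integral is bounded by \eqref{standing}. So $\tr H\equiv0$. The second becomes the linearized layer equation, so $\dot\sigma\equiv0$ by \eqref{hypPhi}. The third gives $H\equiv0$. Now \eqref{fast2} proves the claim.

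\step{Third Step.} Estimate $\partial^\nu\dot U$ with the weight $We^{|\nu|t}$. Use the second step if $|\nu|<j_0$, and \eqref{crude} otherwise. The extra derivatives in $\EE$ contribute at most
\[
R^Cj_0\,(\delta/\rho')\big(\|\dot U\|_{\rho',W}+\|f\|_{\rho',W}\big)
\]
to the sum, and the factor in front is $\lesssim\delta$. The commutators are absorbed by \eqref{comm}. This argument applies to each partial sum of order greater than $j_0$, and these sums are finite by difference quotients. We obtain \eqref{osc}.

Finally, averaging the equation gives
\begin{equation}\label{mean}
\LL_U\av{\dot U}=\av f-\av{(\LL_{U'}-\LL_U)\dot U}.
\end{equation}
The last term has norm $\lesssim\delta^{1/4}\|\dot U\|_{\rho',W}$. The stability of $U$ and \eqref{osc} now give the stability of $U'$.
\end{proof}

We can now correct a thin layer to an exact solution.

\begin{proposition}\label{add}
Let $U$ and $U^\nat$ be as in Lemma \ref{lin}. Suppose also that $\Lambda\le\exp(\delta^{-1/2})$, $W_1\le1$, $W_1^2\succeq W_0$, and that on the strip
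\begin{equation}\label{hypS}
|S|\le R^3\delta^{-1/J}W_1(t)\,e^{-\dist(\mathrm{Re}(y,\theta),0)^2}.
\end{equation}
Then there is a solution $U^\sharp$ on the enlarged space such that
\[
\sigma^\sharp(0)=\sigma(0)+S(0)^\circ,\qquad |U^\sharp-U^\nat|_{\rho R^{-C}}\le\delta^{1/4}.
\]
\end{proposition}

\begin{proof}
All norms are taken at radii $\rho R^{-C}$, and we display only the weight. By \eqref{hypS}, \eqref{Seq} and Cauchy's estimates, $\|U^\nat-U\|_{W_1}\lesssim1$ and $\|\av{U^\nat-U}\|_{W_1}\lesssim\delta^{1/2}$.

The first equation of \eqref{Lag} gives $|P_t|\lesssim\Lambda^2$ in $L^2_t$. Since $P(0)=0$, it follows that $|P|\lesssim\Lambda$ in $L^\infty_t$. Hence the weighted norms of $h_t$ in $L^\infty_t$ and of $h_{tt}$ in $L^2_t$ are $\lesssim\Lambda$ and $\lesssim\Lambda^2$ respectively. Define
\[
V=\big(\mathcal Ih_t,\ S^\circ,\ (G^\nat-G)^\circ;\ \nabla\mathcal Ih_t,\ \nabla\mathcal I\bar h,\ (p^\nat-p)^\circ\big).
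\]
Then $\av V=0$, and \eqref{rankone} gives
\begin{equation}\label{V}
\|U+V-U^\nat\|_{W_1}\lesssim\delta^{1/2}.
\end{equation}

\step{First Step.} Put $[\![v]\!]=\|v\|_{W_1}+\|\av v\|_{W_1^2}$. We show that the residual $f$ of $U+V$ in \eqref{Lag} can be represented so that $[\![f]\!]\lesssim\delta^{1/2}$.

The terms linear in $V$ have mean zero. So $\av f$ is the mean of terms at least quadratic in $V$, and \eqref{prod} bounds it. By \eqref{V} and the properties of $U^\nat$, only three parts of $f^\circ$ remain.

The first is the initial velocity $\mathcal Ih_t(0)$, which is $\lesssim\delta$.

The second is $\nabla\cdot\Pi$, where $\Pi$ is the oscillating part of a flux of $U^\nat$. Here $\Pi k=0$ and $\|\Pi\|_{W_1}\lesssim1$. On functions of mean zero, the symbol of $-i\nabla$ is $\Xi=\Xi'+j(\Lambda/\delta)k$, where $j\in\mathbb Z\setminus\{0\}$ and $\Xi'$ is the symbol of $-i\nabla'$. We may replace $\widehat\Pi$ by $\widehat\Pi\,\Xi\otimes\Xi/|\Xi|^2$ without changing the divergence. Considering separately $|\Xi'|\le\Lambda/(2\delta)$ and its complement, we get
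\[
|\widehat\Pi\,\Xi|/|\Xi|\le2(\delta/\Lambda)\,|\Xi'|\,|\widehat\Pi| .
\]
So the new flux is $\lesssim\delta$.

The third is the inertial term $\mathcal Ih_{tt}$, which is $\lesssim\delta\Lambda$. Its part with $|\Xi'|\le\Lambda/(2\delta)$ is the divergence of a flux $\lesssim\delta^2$. By analyticity, the other part is $\lesssim\Lambda\exp(-\delta^{-3/4})\le\delta$.

\step{Second Step.} Take $U'=U+V$ in Lemma \ref{lin}. By \eqref{prod}, the last term in \eqref{mean} has norm $\lesssim\delta^{1/2}\|\dot U\|_{W_1}$ for the weight $W_1^2$. Since $W_1^2\succeq W_0$, the stability of $U$ and \eqref{osc} give
\[
[\![\dot U]\!]\lesssim[\![\LL_{U'}\dot U]\!].
\]
The equation for $U^\sharp=U'+v$ has the form $\LL_{U'}v=-f-\mathcal N(v)$, where $\mathcal N$ is at least quadratic. On the ball $[\![v]\!]\le\delta^{1/3}$, \eqref{prod} gives
\[
[\![\mathcal N(v)-\mathcal N(v')]\!]\lesssim\delta^{1/3}[\![v-v']\!].
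\]
The contraction principle yields a solution in this ball. The asserted bound follows from \eqref{V} and \eqref{prod}. By Sobolev embedding in the angles, $V+v$ belongs to every $H^k$ on each leaf.
\end{proof}

\section{Proof of Theorem \ref{thm}}

We construct a sequence of exact solutions, starting from the equilibrium and applying Proposition \ref{add} repeatedly. Each correction $U^\sharp-U^\nat$ changes $u,\sigma,A,\bar A,p$ by at most $\delta^{1/5}$, and the sum of all these numbers will be as small as we wish. A layer does not change $u$ or $A-\bar A$. Thus the last two conditions in \eqref{standing} always hold.

If $d=3$, every step commutes with the reflection $\xi_3\mapsto-\xi_3$. The histories at points with $y_0=0$ are therefore planar.

\step{First Step: the induction hypothesis.}
Given $J$ and $L$, put
\[
\eta=e^{-2c_0J},\qquad R=\exp\big(e^{-c_0J/2}L\big).
\]
A \emph{stage} with parameters $(J,L,M)$, where $L^2\le M\le e^{\eta L}$, consists of a time $t_*\ge0$ and solutions $U_0,\dots,U_\ell$, with $\ell\le J+1$, on $[0,t_*+2J^3L/M]\subset[0,1]$. The solution $U_0$ has no angles. On the strip of radius $R^{-J}$, each $U_i$ is bounded by $R$, and for $i\ge1$ it is within $\delta_i^{1/4}$ of a thin layer over $U_{i-1}$. We require $\delta_i\le e^{-L/J^7}$, $\Lambda\le e^{3L}$, and the following four properties.

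\begin{enumerate}
\item[(P1)] With sums taken over all layers built so far, including those of earlier stages,
\[
1+2\beta+\sum\sup|S(t)|\le\mm(t)\le C_*M,\qquad \sum\sup\int|s|\,dt\le\tfrac12\eta L .
\]
Here $\mm$ is nondecreasing, $\int_0^{t_*}\mm\le L/J^2$, and $C_*$ is a large constant.
\end{enumerate}
Put $t_0=t_*+J^3L/M$. For $r\ge0$, let $\W_r$ be the continuous weight which equals $1$ for $t\ge t_0$ and satisfies
\[
\W_r'/\W_r=C_1\mm\ \text{ on }(0,t_*),\qquad \W_r'/\W_r=rM\ \text{ on }(t_*,t_0).
\]
We take $C_1$ large enough to dominate the constants in \eqref{Phi} with $\vartheta=1$.
\begin{enumerate}
\item[(P2)] $U_0$ is $(\W_0,R^J)$-stable at radius $R^{-J}$. The $\ell$ thin layers satisfy \eqref{hypPhi} with the weight $\W_0$.
\item[(P3)] The history of $U_\ell$ at $y=0$ satisfies $|\sigma(t_*)-Me\otimes e|\le M/L$ for a unit vector $e$ in the plane, and $\|A\|_{L^2(t\ge t_*)}\le M^{1/2}/L$.
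\item[(P4)] At every real $y$ and every $t\ge t_*$, the solution $U_\ell$ satisfies either $|\sigma|\le\eta M$ or, for some $c'\in[0,1]$,
\[
|\sigma-c'Me\otimes e|\le\eta M,\qquad |F(y,t)F(0,t_*)^{-1}-I|\le\eta .
\]
\end{enumerate}

To obtain the first stage, take $J$ and then $L$ large, and let $M=L^2$ and $t_*=0$. Let $U_0$ be the equilibrium, with $\omega_0=1$. It is $(1,R^C)$-stable by Lemma \ref{base}. On any of our spaces define
\[
\chi_\varrho=\exp\Big(-\varrho^{-2}\Big[y_0\cdot y_0+\sum_i2\delta_i^{-2}(1-\cos\delta_i\theta_i)\Big]\Big).
\]
Add one angle with $\delta=e^{-L}$ and $k=e=e_1$, and take
\[
S=Me^{-at}\chi_{1/4}\,e\otimes e .
\]
This solves \eqref{Seq} with $s=h=0$. Since $r\le\beta$, \eqref{Phi} with $\vartheta=e^{-c_0J}$ bounds its propagator by $R$. Proposition \ref{add}, with $W_0=W_1=1$, gives $U_1$. Properties (P1)--(P4) follow directly.

\step{Second Step: a new generation of layers.}
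Let a stage be given, with $J$ large and $L$ large in terms of $J$. We restrict time to $[0,T]$, where $T=t_0+t_+/M$. Use $M(t-t_0)$ as the time variable and divide $A,\sigma,a,\beta$ by $M$. By (P3), the history of $U_\ell$ at $y=0$ then becomes a history $H_0$ satisfying \eqref{rest}.

We add layers with the conormals $k_1,\dots,k_J,k_\infty$ of Section 2.3, in this order, always with $\delta=e^{-L}$. For $j\le J$, the rescaled history at the origin of the $j$th new solution serves as $H_j$.

Let us first check the general assumptions of Section 3. All the numbers $\delta_i,\delta$ are at most $R^{-J^4}$, and $\Lambda\le e^{CJL}$ throughout. By (P2) and $\ell$ applications of Lemma \ref{lin}, $U_\ell$ is stable with the weight $\W_0$. Each old or new layer will cost a factor $R^C$ in the radius and in the stability constant. There are at most $2J+2$ of them, so the limits $R^{\mp J^2}$ are respected.

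The new layers will satisfy $\sum\sup\int|s|\le CJt_++O_J(1)\le\frac12\eta L$. So $\int|A|\le\eta L+1$ along every history, and all solutions are bounded by $R^{1/2}$ at real points. By Cauchy's estimates, after narrowing the strip by $R^{-C}$, their values and histories on it differ from the real ones by at most $R^{-20}$. In particular $|U|_\rho\le R$ is recovered after each layer.

Now let $U$ be the solution to which the layer with index $j$ is to be added, and let $\rho$ be its radius. Put $\W=\W_{r_j}$. Inductively, $U$ is stable with the weight $\W_{\bar r}$, where $\bar r$ is the largest rate used so far in this generation, or $0$. By \eqref{rates}, $\W^2\succeq\W_{\bar r}$. We prescribe
\[
S(t_*)=M\zeta_j\chi_\varrho S_j,\qquad \varrho=\rho R^{-C},
\]
and solve \eqref{Seq} in both directions of time, with $h(0)=0$. We must verify \eqref{hypPhi} and \eqref{hypS} with $W_1=\W$, on a strip of radius $\varrho R^{-C}$.

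Consider first any real layer with conormal $k_j$ which has $\int|A^\nat|\le2\eta L$ and satisfies (P4) on $[t_*,t_0]$, with $2\eta$ in place of $\eta$. On that interval $r\le(r_j+C\eta)M$ and $|\sigma^\nat|\le2M$. By \eqref{Phi} with $\vartheta=e^{-c_0J}$,
\begin{equation}\label{wait}
|\Phi(t,t')|\le\exp\big(CJ^3e^{-c_0J}L\big)\,\frac{\W(t)}{\W(t')}\qquad(t_*\le t'\le t\le t_0).
\end{equation}
By \eqref{seed}, this applies to every member of the $j$th family. On $[t_0,T]$ we use \eqref{Phi} with $\vartheta=1$ if $j\le J$, and Lemma \ref{latch}(i) if $j=\infty$. Thus the family satisfies $|\Phi(t,t')|\le R^{1/3}\W(t)/\W(t')$ on $[t_*,T]$. Also $M\zeta_j\le R^{1/3}\W(t_*)$ by \eqref{seed}. Integrating in $\zeta$, we get
\[
|S(t)|\le R^{2/3}(\zeta/\zeta_j)\,\W(t)\qquad(t\ge t_*).
\]

Call a point of the strip \emph{near} if its real part is within $L\varrho$ of the origin, and \emph{far} otherwise. At a near point, compare our layer with the member $\zeta=\zeta_j\chi_\varrho(\mathrm{Re}(y,\theta))$ of the family. The coefficients of \eqref{Seq} differ in $L^1_t$ by an arbitrarily large negative power of $R$, provided the exponents $C$ above are large. The same is true of the relative difference of the data. The equation is quadratic and vanishes at $S=0$. Duhamel's formula therefore bounds the difference of the two solutions by
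\[
R^{-10}(\zeta/\zeta_j)\,\W(t),
\]
and the bound for the propagator is at most doubled.

At a far point,
\[
|\chi_\varrho|\le e^{-cL^2}e^{-\dist(\mathrm{Re}(y,\theta),0)^2}.
\]
The underlying history satisfies $|\sigma|\le CJM$, so small solutions of \eqref{Seq} grow by at most $e^{CJ^4L}$. The layer is thus negligible there. Its propagator obeys \eqref{wait}, and on $[t_0,T]$ it is at most $\exp(CJt_++C\eta L)$. Here we used that (P4) persists on $[t_*,t_0]$ with $2\eta$ as layers are added. Indeed, near points are within $o(1)$ of the state of rest in the rescaled variables, and far points change by at most $R^{-1}$ at each step.

On $[0,t_*]$, (P1) shows that small solutions of \eqref{Seq}, and also $\W$, vary by factors at most $e^{CL/J^2}$. This is covered by the factor $\delta^{-1/J}$ in \eqref{hypS}. By \eqref{Phi}, the propagator there is at most $C\W(t)/\W(t')$. We also record that
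\begin{equation}\label{data}
|S(t)|\le e^{-r_1J^3L/2}\,e^{-\dist(\mathrm{Re}(y,\theta),0)^2}\qquad(0\le t\le t_*).
\end{equation}

We have constructed a thin layer satisfying \eqref{hypPhi} and \eqref{hypS}. Proposition \ref{add} gives the next solution, and Lemma \ref{lin} gives its stability. For $j\le J$, its history at the origin is within $L^{-2}$ of the member $\zeta=\zeta_j$, as required of $H_j$. The bounds used above for $\int|s|$ and $|\sigma|$ follow from Lemmas \ref{flips} and \ref{latch} and the comparison at near points.

\step{Third Step: the next stage.}
After the last layer, translate its angle so that the origin corresponds to $\zeta=\zeta_*$. This is a near point, since smaller amplitudes stay negligible. Restrict the $\ell$ old angles to the leaf through the origin, and replace $\omega_0$ by the old value of $\Lambda$. This loses at most a factor $2$ in the radius and preserves the total frequency and the pointwise bounds.

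The old $U_\ell$ becomes the new $U_0$, and it is followed by the $J+1$ new solutions. We claim that they form a stage with
\[
J'\in\{J,J+1\},\qquad L'=J^7L,\qquad M'=KM,\qquad t_*'=t_0+t_1/M,
\]
for either choice of $J'$.

Since $K\ge e^{4c_0J}$, we have $t_1+2J'^3L'/K\le t_+$. So the new time interval lies in $[0,T]$. The conditions on $M'$, $\delta$, $\Lambda$ and the radius follow from $e^{4c_0J}\le K\le e^{CJ}$ and $R'\ge R^{J^6}$.

For (P1), we add to $\mm$ the negligible constant coming from \eqref{data}, the amount $CJM$ for $t\ge t_*$, and the amount $CKM$ for $t\ge t_0$. The resulting function $\mm'$ is at most $C_*M'$, and
\[
\int_0^{t_*'}\mm'\,dt\le CJ^4L+CKt_1\le L'/J'^2 .
\]
Also $\eta L\le\frac12\eta'L'$.

For (P2), apply Lemma \ref{base} to the new $U_0$ with the \emph{old} function $\mm$. Its integral after $t_*'$ is at most $C_*t_+$, so this part of the weight costs less than a factor $R$. The propagators of the new layers are at most $R$ after $t_*'$. Before $t_*'$ they are controlled by \eqref{Phi} and $\mm'$.

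Property (P3) follows from Lemma \ref{latch}(iii), because $K^{1/2}\ge CJ^8$. Property (P4) follows from Lemma \ref{latch}(ii) at the near points of the last layer. At its far points, $|\sigma|\le CJM\le\eta'M'$. The claim is proved.

\step{Fourth Step: the limit.}
We iterate, increasing $J$ by one whenever $L$ has become large enough for the larger value. This gives stages with $J_n\to\infty$, $L_{n+1}=J_n^7L_n$ and $M_n\to\infty$. Their times $t_{*,n}$ increase to a limit $t_\infty\le2J_1^3/L_1$, which belongs to all their time intervals.

Restrict the last solution of the $n$th stage to the leaf through the origin. By Proposition \ref{equiv} and (P3), we obtain a smooth solution $(u_n,\tau_n)$ of \eqref{OB} on $[0,t_\infty]$ with
\begin{equation}\label{large}
u_n(0)=0,\qquad \|\tau_n(t_{*,n})\|_{L^\infty}\ge M_n/2 .
\end{equation}

By \eqref{data}, the difference $\tau_{n+1}(0)-\tau_n(0)$ is holomorphic on a strip of width $e^{-CJ_nL_n}$. On that strip it is bounded by
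\[
CJ_n\,e^{-r_1J_n^3L_n/2}\,e^{-|\mathrm{Re}\,x|^2}.
\]
Since $J_n\to\infty$, Cauchy's estimates show that $\tau_n(0)$ converges in $\mathcal S(\R^d)$. Let $\tau_0$ be the limit.

The first term $\tau_1(0)$ is bounded below by $-CL_1^2e^{-L_1}I$. Its $L^1$ and $L^2$ norms are at most $CL_1^2e^{-L_1/2}$. For $L_1$ large, $\tau_0$ therefore has the properties stated in the theorem, $t_\infty\le\varepsilon$, and $\sup|u_n|\le\varepsilon$.

Let $(u,\tau)$ be the maximal smooth solution with data $(0,\tau_0)$; see \cite{CM} for local existence and uniqueness. The usual $H^3$ energy estimate for a difference of solutions shows that $(u_n,\tau_n)\to(u,\tau)$ in $C([0,t];H^3)$ whenever $t<T^*$ and $t\le t_\infty$. If $T^*>t_\infty$, this contradicts \eqref{large}. Hence $T^*\le t_\infty\le\varepsilon$, and $|u|\le\varepsilon$ on $[0,T^*)$.

Finally, suppose that $\int_0^{T^*}\|\nabla u\|_{L^\infty}dt<\infty$. Then $\tau$ is bounded by the stress equation. The energy inequality
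\[
\frac d{dt}\|(u,\tau)\|_{H^k}^2\le C_k\big(1+\|\nabla u\|_{L^\infty}+\|\tau\|_{L^\infty}^2\big)\|(u,\tau)\|_{H^k}^2\qquad(k\ge3)
\]
would then continue the solution beyond $T^*$. This contradiction completes the proof. \qed

\end{document}
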